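# Streak formation near 3D Couette flow beyond the exponent 2/3, and in Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bedrossian, Germain and Masmoudi proved that Gevrey-$1/s$ perturbations of 3D Couette flow, with $s>1/2$ and size $\epsilon<\nu^{2/3+\delta}$, exist until time $c_0/\epsilon$ and relax to streaks. We prove this for every $s\in[0,1)$ under the condition $\epsilon\le\nu^{(2-s)/3+\delta}$, where $s=0$ means finite Sobolev regularity. For analytic data this gives the exponent $1/3+\delta$, and $1/3$ cannot be lowered.

## 1. Introduction

On $\mathbb T\times\mathbb R\times\mathbb T$, a perturbation $u$ of the Couette flow $ye_1$ solves
$$\partial_tu+y\partial_xu+u^2e_1+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \nabla\cdot u=0,\qquad u(0)=u_{in}.\tag{1.1}$$
Write $\bar u$ for the $x$-average, $u_{\neq}=u-\bar u$, and $u^\perp=(u^2,u^3)$. Solutions independent of $x$ are called *streaks*.

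For a frequency $\xi=(k,\eta,l)$ put $\langle\xi\rangle=1+|k|+|\eta|+|l|$, and put $\langle t\rangle=1+t$. Define
$$\|f\|_\lambda=\|W_\lambda\hat f\|_{L^2},\qquad W_\lambda(\xi)=\begin{cases}e^{\lambda\langle\xi\rangle^s},&0<s<1,\\ \langle\xi\rangle^\lambda,&s=0.\end{cases}$$

### Known results

Global stability for data of size $c\nu$ was proved by Bedrossian–Germain–Masmoudi in Gevrey classes [1]. After their Sobolev result at size $\nu^{3/2}$ [3], Wei–Zhang reached size $c\nu$ in $H^2$ [10].

For larger data, the best result I know of is [2, Theorem 1]. It assumes $s\in(1/2,1)$ and $\|u_{in}\|_{\lambda_0}\le\epsilon<\nu^{2/3+\delta}$. It gives existence until $c_0/\epsilon$, linear lift-up of $\bar u^1$ up to an error $O(c_0^2)$, and, in a moving frame,
$$(u^1_{\neq},u^2_{\neq},u^3_{\neq})=\epsilon\langle\nu t^3\rangle^{-\alpha}\,O\big(t^{\delta_1},\langle t\rangle^{-1},1\big).$$
This is still the above-threshold result quoted in the recent paper [6].

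### The new result

**Theorem 1.** *Let $0\le s<1$, $\delta>0$, $\alpha\ge1$ and $\lambda_0>\lambda_\infty>0$. If $s=0$, assume that $\lambda_0-\lambda_\infty$ is large enough in terms of $\delta$ and $\alpha$. There are $c_0,\nu_0,C>0$ with the following property. Suppose that $\nu\le\nu_0$, $\nabla\cdot u_{in}=0$, and*
$$\|u_{in}\|_{\lambda_0}\le\epsilon,\qquad \nu\le\epsilon\le\nu^{\frac{2-s}3+\delta}.$$
*Then the classical solution of (1.1) exists on $[0,c_0/\epsilon]$. On this interval, with $f(t,x,y,z)=u(t,x+ty+t\bar u^1(t,y,z),y,z)$,*
$$\|\bar u^\perp\|_{\lambda_\infty}\le C\epsilon,\qquad \|\bar u^1\|_{\lambda_\infty}\le C\epsilon\langle t\rangle,\tag{1.2}$$
$$\|\bar u^\perp-e^{\nu t\Delta}\bar u_{in}^\perp\|_{\lambda_\infty}\le C\epsilon^2t,\qquad \|\bar u^1-e^{\nu t\Delta}(\bar u^1_{in}-t\bar u^2_{in})\|_{\lambda_\infty}\le C\epsilon^2t\langle t\rangle,\tag{1.3}$$
$$\|f_{\neq}\|_{\lambda_\infty}\le \frac{C\epsilon}{\langle\nu t^3\rangle^{\alpha}},\qquad \|f^2_{\neq}\|_{\lambda_\infty}\le \frac{C\epsilon\,(\langle t\rangle^{-1}+\epsilon t)}{\langle\nu t^3\rangle^{\alpha}}.\tag{1.4}$$

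This improves [2] in three ways.

1. **Size.** For every $s\in(1/2,1)$, the exponent drops from $2/3$ to $(2-s)/3<1/2$. Analytic data lie in all these classes, so for them $\epsilon\le\nu^{1/3+\delta}$ suffices.
2. **Regularity.** Every Gevrey class has an exponent below $2/3$. At the size allowed in [2], Sobolev regularity suffices.
3. **Estimates.** The loss $t^{\delta_1}$ disappears. When $\epsilon\le\nu^{2/3}$ we have $\epsilon t\lesssim\langle\nu t^3\rangle/\langle t\rangle$, so (1.4) also recovers the damping rate of [2].

The restriction $\epsilon\ge\nu$ only selects the above-threshold regime, as in [2]. That paper also allows an exponentially small $H^3$ remainder in the data. By [2, Lemma 2.1] such solutions enter the Gevrey class at a time $O(1)$, from which Theorem 1 applies.

**The exponent $1/3$ is optimal for relaxation before time $1/\epsilon$.** If $\partial_t\varphi+y\partial_x\varphi=\nu\Delta\varphi$, then $u=(0,0,\varphi(t,x,y))$ solves (1.1) exactly. Take $\hat\varphi(0)$ supported in $|k|=1$, $|\eta|\le1$. Then $\bar u=0$ and $\|u(t)\|_{L^2}\ge e^{-C\nu\langle t\rangle^3}\|u_{in}\|_{L^2}$. For $\epsilon\gg\nu^{1/3}$ there is therefore no appreciable decay by time $1/\epsilon$. I do not claim that $(2-s)/3$ is optimal for fixed $s<1$.

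### Method

We split time at a value $T$ slightly larger than $\nu^{-1/3}$. Before $T$ we estimate the velocity itself, in a norm that gives a small weight to its streamwise component. This top-order estimate is allowed to lose powers of $T$. Interpolation and Duhamel's formula then recover sharp lower-order bounds. At time $T$ the solution is within an arbitrary power of $\nu$ of a streak, so afterwards a stability estimate with polynomial losses is enough.

Shear-adapted coordinates and weights that decrease at Orr's critical times come from [4, 5, 1–3]. Our unknown $w^2$ is a version of the good unknown of [10]. A trade-off between size and Gevrey index was found in two dimensions in [9]. The Gevrey transport estimate follows [7, 8]. Only the local theory is used without proof.

## 2. Conventions and tools

**Local theory.** Let $\nu>0$ and let $\hat u_{in}$ have compact support. Then (1.1) has a unique smooth solution, which continues as long as its $H^3$ norm stays bounded. On compact time intervals, $e^{r|\nabla|}[u(t,x+ty,y,z)]$ is $C^1$ in time with values in $L^2$, for some $r>0$ (see [7] and [2, Lemmas 2.1–2.2]).

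It suffices to treat such data. The general case follows by Fourier truncation, the $L^2$ estimate for differences, and Fatou's lemma. Thus all norms below are finite and continuous in time.

**Radii.** All radii $\lambda$ lie in $[\lambda_\infty,\lambda_0]$. We write $\lambda-$ for a radius smaller than $\lambda$ by enough to absorb a bounded number of derivatives. This loss is arbitrarily small if $s>0$, and is an absolute constant if $s=0$. The number of losses depends only on $s,\delta,\alpha$, so all radii can be kept above $\lambda_\infty$.

By increasing $\lambda_\infty$, we may assume that $\lambda_\infty>s\lambda_0$ if $s>0$, and that $\lambda_\infty$ exceeds a large absolute constant if $s=0$.

**Frequencies.** Implicit constants depend only on $s,\delta,\alpha,\lambda_0,\lambda_\infty$. We always write $\xi=\xi'+\zeta$, and a prime on a symbol means evaluation at $\xi'$. The notation $a\preceq b$ means $a\lesssim\langle\zeta\rangle^Cb$, with $C$ absolute when $s=0$. An unmarked norm is the $L^2$ norm.

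If $s>0$, fix $\lambda_*\in(s\lambda_0,\lambda_\infty)$ and put $\mathcal E(\zeta)=e^{\lambda_*\langle\zeta\rangle^s}$. If $s=0$, put $\mathcal E=1$. Concavity gives
$$W_\lambda\lesssim e^{s\lambda_0\langle\zeta\rangle^s}W_\lambda'\quad\text{if }\langle\zeta\rangle\le\langle\xi'\rangle,\qquad\quad \langle\xi'\rangle\,|\log W_\lambda-\log W'_\lambda|\preceq\langle\xi'\rangle^s.\tag{2.1}$$
Also
$$\|\langle\zeta\rangle^C\mathcal E\hat\varphi\|_{L^1}\lesssim[\varphi]:=\|\varphi\|_{\lambda_\infty}.\tag{2.2}$$
In particular $\|\varphi\psi\|_\lambda\lesssim\|\varphi\|_\lambda\|\psi\|_\lambda$.

For a real vector field $b$ and a possibly matrix-valued Fourier multiplier $\mathcal A$,
$$\operatorname{Re}\langle\mathcal A(b\cdot\nabla\varphi),\mathcal A\varphi\rangle=\operatorname{Re}\langle[\mathcal A,b\cdot\nabla]\varphi,\mathcal A\varphi\rangle-\tfrac12\int(\nabla\cdot b)|\mathcal A\varphi|^2.\tag{2.3}$$
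The commutator has Fourier integrand $i(\hat b(\zeta)\cdot\xi')(\mathcal A-\mathcal A')\hat\varphi(\xi')$.

**Lemma 2.**

(a) $|\operatorname{Re}\langle b\cdot\nabla\varphi,\varphi\rangle_\lambda|\lesssim\|b\|_\lambda\|\langle\nabla\rangle^{s/2}\varphi\|_\lambda^2$.

(b) *If $\|\phi\|_\lambda$ is small enough, then $\|\varphi\circ(\mathrm{id}+\phi)^{\pm1}\|_{\lambda-}\lesssim\|\varphi\|_\lambda$.*

*Proof.* (a) Use (2.3). Where $\langle\zeta\rangle\le\langle\xi'\rangle$, (2.1) gives
$$\langle\xi'\rangle|W_\lambda-W'_\lambda|\preceq\mathcal E(\zeta)\langle\xi\rangle^{s/2}\langle\xi'\rangle^{s/2}W'_\lambda.$$
Elsewhere $|W_\lambda-W_\lambda'|\lesssim W_\lambda(\zeta)\mathcal E(\xi')$. Apply Young's inequality and (2.2).

(b) The function $\varphi_\tau=\varphi\circ(\mathrm{id}+\tau\phi)$ solves $\partial_\tau\varphi_\tau=b_\tau\cdot\nabla\varphi_\tau$ with $b_\tau=(I+\tau D\phi)^{-1}\phi$. By (a), its norm with weight $W_{\lambda-}\exp(-C\|\phi\|_\lambda\tau\langle\xi\rangle^s)$ is nonincreasing. For the inverse map, run the equation backward from $\tau=1$. ∎

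## 3. The multipliers

Let $\kappa=\min(\delta,s)/6$ if $s>0$, and $\kappa=\min(\delta,1)/6$ if $s=0$. In Sections 3 and 4, $T$ is large, $0\le t\le T$, and we assume
$$0<\nu T^3\le L:=T^\kappa,\qquad \epsilon\le T^{s-2}L^{-10}.\tag{3.1}$$
Set
$$\theta=T^{s-1}/L,\qquad \beta=\epsilon T/\theta\le L^{-9},\qquad \eta_L=\eta-kt,\qquad \xi_L=(k,\eta_L,l).$$

### 3.1 A weight for the critical times

Let $N=\max(1,|k|,|\eta|,|l|)$. Put $k_*=N^{s-\kappa}$ if $s>0$, and $k_*=1/L$ if $s=0$. In both cases
$$\theta\min(T,N)\le k_*.\tag{3.2}$$
With the supremum taken over integers, define
$$\gamma_1=\sup_{j\ge1}\frac{\min(j,k_*)}{j+|N-jt|},\qquad \gamma=\frac1{\langle t\rangle}+\mathbf 1_{t\le2N}\gamma_1,\qquad \Gamma=\gamma+\theta\frac{\langle\xi\rangle^s}{\langle t\rangle^s},$$
$$A=W_{\lambda_0}\exp\Big(-K\int_0^t\Gamma\,d\tau\Big).$$
Here $K$ is an absolute constant chosen in §4.3. Since $\epsilon=\beta\theta/T$,
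$$\epsilon\big(\theta^{-1}+\langle\xi\rangle^s+t\gamma+\min(T,\langle\xi\rangle)\big)\lesssim\beta\Gamma.\tag{3.3}$$

**Lemma 3.**

(a) *We have $\gamma\preceq\gamma'$ and $\Gamma\preceq\Gamma'$. For $k\neq0$, $\min(|k|,k_*)/|\xi_L|\le C\gamma$ with $C$ absolute.*

(b) *$A\gtrsim T^{-K}W_\lambda$ for each fixed $\lambda<\lambda_0$.*

(c) *If $\langle\zeta\rangle\le\langle\xi'\rangle$, then $A\lesssim\mathcal E(\zeta)A'$ and $\epsilon\langle\xi'\rangle|A-A'|\preceq\mathcal E(\zeta)\beta\Gamma'A'$.*

*Proof.* (a) For $t\ge2N$ we have $\gamma_1\le2/\langle t\rangle$, so $\gamma\approx\langle t\rangle^{-1}+\gamma_1$. The comparison at $\xi$ and $\xi'$ holds term by term in the supremum. For the last claim, take $j=|k|$ if $N=|\eta|$. Otherwise $|\eta|\le|\xi_L|$, and so $|k|\langle t\rangle\le3|\xi_L|$.

For (b) and (c), put $\Phi(t,N)=\int_0^{\min(t,2N)}\gamma_1\,d\tau$ and $\sigma=\max(s-\kappa/2,0)$. We claim that, for $R\ge0$,
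$$\Phi\lesssim N^\sigma,\qquad N|\partial_N\Phi|\le2\Phi+t\gamma_1,\qquad |\Phi(t,N+R)-\Phi(t,N)|\lesssim\langle R\rangle^\sigma.\tag{3.4}$$

*First bound.* A term with $j\le N$ has integral at most $2k_*j^{-1}\log(1+2N)$ over $[0,2N]$. All terms with $j>N$ are at most $2k_*/(N\langle\tau\rangle)$. Hence $\Phi\lesssim k_*\log^2(2N)$. This suffices if $s>0$, or if $s=0$ and $N\le T^2$. In the remaining case use $\gamma_1\le k_*\langle t\rangle/N$, which follows from $N\le\langle t\rangle(j+|N-jt|)$.

*Second bound.* Rescaling time gives
$$\Phi=\int_0^{\min(t/N,2)}\sup_j\frac{N\min(j,k_*)}{j+N|1-j\tau|}\,d\tau.$$
The derivative of the logarithm of the integrand with respect to $\log N$ lies in $[0,2]$. The upper endpoint contributes at most $t\gamma_1$.

*Third bound.* It follows from the first if $s=0$ or $R\ge N$. Otherwise, separating $j\ge2N/t$ from $j<2N/t$ gives
$$\frac{t\gamma_1}N\le\frac2N+\frac{\min(2,tN^{s-\kappa-1})}{1+\operatorname{dist}(N,t\mathbb Z)}.$$
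The integral of $(1+\operatorname{dist}(\cdot,t\mathbb Z))^{-1}$ over an interval of length $R$ is $O((1+R/t)\log(2+R))$. So the increment of $\Phi$ is
$$\lesssim RN^{\sigma-1}+(1+RN^{s-\kappa-1})\log(2+R)\lesssim\langle R\rangle^\sigma.$$
This proves (3.4).

Now $A=\langle t\rangle^{-K}e^{-K\Phi}W_{\lambda_0}e^{-a(t)\langle\xi\rangle^s}$, where $a(t)=K\theta\int_0^t\langle\tau\rangle^{-s}d\tau\lesssim1/L$. Thus (2.1) and (3.4) give (b), the first part of (c), and
$$\langle\xi'\rangle|\log A-\log A'|\preceq\langle\xi'\rangle^s+t\gamma'.$$
The second part of (c) follows from (3.3). ∎

### 3.2 A weight for the linear growth

Put
$$\rho=\max\big(1,\sqrt{k^2+l^2}\big),\qquad \tilde\rho=\max\Big(\rho,\frac{|\eta|}{2T}\Big),\qquad n=\rho+\frac{|\eta|}{\langle t\rangle},$$
$$\mathsf p(t)=(\rho,\eta-kt)\in\mathbb R^2,\qquad \mu=\min_{0\le\tau\le t}|\mathsf p(\tau)|,\qquad \omega=\frac{\min(\langle t\rangle,\langle\xi\rangle)}{\mu}.$$
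Since $|\eta|\le\langle t\rangle\mu$,
$$\tilde\rho\le\mu\le\langle\xi\rangle,\qquad n\le2\mu,\qquad n\le4T\tilde\rho/\langle t\rangle.\tag{3.5}$$
Define
$$q=\frac{(k\eta_L)_++|k|\rho}{|\mathsf p|^2},\qquad m_0=e^{-\int_0^tq\,d\tau},\qquad \chi=\min\big(1,(|k|/k_*-1)_+\big),\qquad m=m_0^{\chi}.$$
Integration gives $m_0=\mu\,|\mathsf p(0)|^{-1}e^{-\Psi}$, where $\Psi\in[0,\pi]$ is the angle between $\mathsf p(0)$ and $\mathsf p(t)$. In particular $\langle\xi\rangle^{-1}\lesssim m\le1$.

**Lemma 4.** *We have $|m/m'-1|\preceq\omega'$. If $k=k'$, then $m\preceq m'$.*

*Proof.* Suppose first that $s>0$ and $\langle\zeta\rangle\ge c\sqrt{k_*'}$, for a small absolute $c$. Then $\langle\xi'\rangle\preceq1$ and both claims are immediate. In all other cases, write
$$\frac m{m'}=\Big(\frac\mu{\mu'}\Big)^{\chi}\cdot\Big(\frac{|\mathsf p'(0)|}{|\mathsf p(0)|}\Big)^{\chi}\cdot e^{-\chi(\Psi-\Psi')}\cdot(m_0')^{\chi-\chi'}.$$
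For $\tau\le t$ we have $|\mathsf p(\tau)-\mathsf p'(\tau)|\le|\zeta|+t|k-k'|$. Together with $\mu\le\langle\xi\rangle$, this shows that the first factor differs from $1$ by $\preceq\omega'$. It also shows that this factor is $\preceq1$ if $k=k'$.

Each remaining factor differs from $1$ by $\preceq\min(1,\langle t\rangle/\mu')\le\omega'$. For the second and third factors this follows from the same bound on $\mathsf p-\mathsf p'$.

The fourth factor equals $1$ if $s=0$, provided we set $\chi=1$ also at $k=0$, where $m_0=1$. If $s>0$, then $\chi=\chi'$ unless $k_*'/2\le|k'|\le4k_*'$. In that range $|\chi-\chi'|\lesssim|\zeta|/k_*'$. Since $q\le2|k|/|\mathsf p|$, we have $|\log m_0'|\lesssim\min(\log 2N',|k'|t/\mu')$. Hence
$$|\chi-\chi'|\,|\log m_0'|\lesssim\min(1,|\zeta|t/\mu').\qquad∎$$

For a sufficiently large fixed $C_1$, define the envelope
$$\tilde m(\xi')=\sup_\zeta\langle\zeta\rangle^{-C_1}m(\xi'+\zeta).$$
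Lemma 4 and the fact that $m=1$ for $|k|\le k_*$ give
$$m\le\tilde m\le1,\qquad \tilde m\preceq\tilde m',\qquad \tilde m\lesssim m\,(1+\omega\mathbf 1_{|k|>k_*}).\tag{3.6}$$

### 3.3 The anisotropic norm

For $a\in\mathbb C^3$ set
$$Ba=(\theta a^1,a^2,a^3,\mathbf e\cdot a),\qquad \mathbf e=(k,0,l)/\tilde\rho,\qquad \mathcal A=AmB.$$
Then $\theta|a|\le|Ba|\le2|a|$. Let $a_*=0$ if $k=0$ and $\langle\xi\rangle\le T$, and let $a_*=a^2$ otherwise. The linear operator in Section 4 will have symbol
$$\mathcal La=-a_*e_1+\frac{2k\,\xi_L}{|\xi_L|^2}\,a^2.$$
The flow $\dot a=\mathcal La$ preserves the constraint $\xi_L\cdot a=0$.

**Lemma 5.** *If $\xi_L\cdot a=0$, then, with $C$ absolute,*
$$|a_*|\le C\min\big(1,\langle\xi\rangle/\langle t\rangle\big)|Ba|,\qquad \theta|a_*|\le C\Gamma|Ba|,\tag{3.7}$$
$$\operatorname{Re}\langle B\mathcal La,Ba\rangle\le(\chi q+C\Gamma)|Ba|^2,\tag{3.8}$$
$$\epsilon\,\tilde m\,(|a|+\langle t\rangle|a_*|)\lesssim\beta\Gamma m|Ba|.\tag{3.9}$$
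*If instead $\xi_L'\cdot a=0$ and $\langle\zeta\rangle\le\langle\xi'\rangle$, then*
$$\epsilon\,n'|(\mathcal A-\mathcal A')a|\preceq\mathcal E(\zeta)\,\beta\Gamma'|\mathcal A'a|.\tag{3.10}$$

*Proof.* The constraint gives
$$|Ba|^2=\theta^2|a^1|^2+|a^3|^2+(1+\eta_L^2/\tilde\rho^2)|a^2|^2.\tag{3.11}$$
For $k\ne0$, using also $ka^1=\tilde\rho\,\mathbf e\cdot a-la^3$, we get
$$|a^2|\le\frac{\tilde\rho}{|\xi_L|}|Ba|,\qquad |a|\lesssim\tilde\rho|Ba|.\tag{3.12}$$

*Proof of (3.7).* If $k\ne0$ and $\langle t\rangle\ge4\langle\xi\rangle$, then $|\xi_L|\ge\langle t\rangle/2$, and (3.12) applies. In every other case either $a_*=0$ or $\langle\xi\rangle\ge\langle t\rangle/4$.

*Proof of (3.8).* For $k=0$ this follows from (3.7). For $k\ne0$, differentiate (3.11) along $\dot a=\mathcal La$, noting that $B$ does not depend on time. Half the logarithmic derivative of the last term is
$$\frac{2k\eta_L}{|\xi_L|^2}-\frac{k\eta_L}{\tilde\rho^2+\eta_L^2}.$$
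This equals $k\eta_L/|\xi_L|^2$ if $\tilde\rho=\rho$. Otherwise $|\eta_L|\ge T|k|$, and it is at most $3/T$. Moreover $|\dot a^1|\le|a^2|$ and $|\dot a^3|\le2|k|\rho|a^2|/|\xi_L|^2$. Thus
$$\operatorname{Re}\langle B\mathcal La,Ba\rangle\le(q+3/T)|Ba|^2+\theta|a^2||Ba|.$$
Finally, $\chi<1$ implies $|k|<2k_*$. So $(1-\chi)q\le C\gamma$ by Lemma 3(a).

*Proof of (3.9).* By (3.3) and (3.7), $\epsilon(|a|+\langle t\rangle|a_*|)\lesssim\beta\Gamma|Ba|$. By (3.6), it remains to treat the extra factor $\omega$ when $|k|>k_*$. There, (3.5) and (3.12) give
$$\epsilon\omega(|a|+\langle t\rangle|a^2|)\lesssim\epsilon\min(T,N)\Big(1+\frac T{|\xi_L|}\Big)|Ba|.$$
The first term is covered by (3.3). By (3.2) and Lemma 3(a), the second is at most $\beta k_*|\xi_L|^{-1}|Ba|\lesssim\beta\gamma|Ba|$.

*Proof of (3.10).* Write
$$\mathcal A-\mathcal A'=(A-A')m'B'+A(m-m')B'+Am(B-B').$$
Lemma 3(c) handles the first term, and lets us replace $A$ by $\mathcal E(\zeta)A'$ in the others. For the second term use Lemma 4 and
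$$\epsilon n'\omega'\lesssim\epsilon\min(T,\langle\xi'\rangle)\lesssim\beta\Gamma'.$$
For the third, $|\mathbf e-\mathbf e'|\lesssim|\zeta|/\tilde\rho'$. By (3.5), (3.6) and (3.12),
$$\epsilon n'm|(B-B')a|\preceq m'\epsilon n'(1+\omega'\mathbf 1_{k'\ne0})\frac{|a|}{\tilde\rho'}\lesssim m'\Big(\frac{\epsilon T}{\theta\langle t\rangle}+\epsilon n'\omega'\Big)|B'a|\lesssim\beta\Gamma'm'|B'a|.\quad∎$$

**Lemma 6.** *Let $S(t,\tau)$ be the propagator of $\dot a=\mathcal La-\nu|\xi_L|^2a$ on vectors satisfying the constraint. For $0\le\tau\le t\le T$ we have $|S(t,\tau)|\lesssim\langle\xi\rangle^4$. If $k\ne0$, then $|S(t,\tau)|\lesssim\langle\xi\rangle^4e^{-\nu^{1/3}(t-\tau)}$.*

*Proof.* First omit viscosity. For $k=0$ the growth is at most $1+T\mathbf 1_{\langle\xi\rangle>T}$.

For $k\ne0$, the quantity $|\xi_L|^2a^2$ is conserved. We also have $|a^2|\le\rho|a|/|\xi_L|$ and $\langle t\rangle/\langle\xi\rangle\lesssim|\xi_L|\le\langle t\rangle\langle\xi\rangle$. Hence
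$$|\dot a(t)|\le3|a^2(t)|\lesssim\langle\xi\rangle^4\langle\tau\rangle\langle t\rangle^{-2}|a(\tau)|.$$
Integrate in $t$. Viscosity contributes a scalar factor at most $e^{-\nu k^2(t-\tau)^3/12}$. ∎

## 4. The interval $[0,T]$

Let $\lambda_1=(\lambda_0+\lambda_\infty)/2$ and $\lambda_2=(\lambda_1+\lambda_\infty)/2$. Put $d=3(16+2\alpha)$.

**Proposition 7.** *Assume (3.1) and $\|u_{in}\|_{\lambda_0}\le\epsilon$, with $T$ large. Then the solution exists on $[0,T]$, and there*
$$\|\bar u^\perp\|_{\lambda_2}+\frac{\|\bar u^1\|_{\lambda_2}}{\langle t\rangle}\lesssim\epsilon,\qquad \|f_{\neq}\|_{\lambda_2}+\frac{\|f^2_{\neq}\|_{\lambda_2}}{\langle t\rangle^{-1}+\epsilon t}\lesssim\epsilon\big(e^{-\nu^{1/3}t}+T^{-d}\big).$$

No lower bound on $\nu$ is needed here. So the proposition also gives a lifespan of almost $\epsilon^{-1/(2-s)}$, uniformly as $\nu\to0$.

### 4.1 Coordinates and equations

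Given $h(t,Y,Z)$, set $x=X+tY$, $y=Y+h$, $z=Z$, and
$$J=1+h_Y,\qquad M=\begin{pmatrix}J&0&0\\0&1&-h_Z\\0&0&J\end{pmatrix},\qquad I+H=J^{-1}MM^{\mathsf T}.$$
Let $\nabla_L=(\partial_X,\partial_Y-t\partial_X,\partial_Z)$, $\Delta_L=\nabla_L\cdot\nabla_L$ and $\mathbb Q=\nabla_L\Delta_L^{-1}\nabla_L\cdot$. The physical gradient, divergence and Laplacian become
$$J^{-1}M^{\mathsf T}\nabla_L,\qquad J^{-1}\nabla_L\cdot(M\,\cdot),\qquad \Delta_h:=J^{-1}\nabla_L\cdot(I+H)\nabla_L.\tag{4.1}$$
In the rest of this section $\nabla=\nabla_{X,Y,Z}$. Put
$$v=u+he_1,\qquad w=Mv.$$
Then the full velocity is $Ye_1+v$, and $\nabla_L\cdot w=0$.

Let $P$ be the Fourier projection onto $\langle\xi\rangle\le T$. We choose $h$ by
$$h_t=\nu\Delta_Lh+P\bar w^2,\qquad h(0)=0.\tag{4.2}$$
Since $\bar w^2=\bar u^2(t,Y+h,Z)-h_Z\bar u^3(t,Y+h,Z)$, this is a locally Lipschitz ODE on $PL^2$ while $|h_Y|<1/2$. In particular $\hat h$ is supported in $\langle\xi\rangle\le T$.

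Put $w_*=w^2-P\bar w^2$, in agreement with §3.3. The material derivative is $\mathcal D=\partial_t+b\cdot\nabla_L=\partial_t+U\cdot\nabla$, where
$$b=J^{-1}(w^1,\;w_*-\nu\Delta_Lh,\;w^3),\qquad U=(b^1-tb^2,\;b^2,\;b^3).$$
With $\Pi=\nabla_Lp$, the Navier–Stokes equations read
$$\mathcal Dv+b^2e_1+J^{-1}M^{\mathsf T}\Pi=\nu\Delta_h(v-he_1).$$
Multiply by $M$. The terms $\nu\Delta_Lh\,e_1$ cancel, leaving
$$\partial_tw+w_*e_1+(I+H)\Pi-\nu\Delta_Lw=F:=-U\cdot\nabla w+(\mathcal DM)v+\nu V,$$
$$V=M\Delta_h(M^{-1}w)-\Delta_Lw-\nabla_L\cdot(H\nabla_Lh)\,e_1.$$
Since $\nabla_L\cdot\partial_tw=\partial_Xw^2$, taking the divergence gives
$$\Pi=\Pi_0+\mathbb Q(F-H\Pi),\qquad \Pi_0=-2\nabla_L\Delta_L^{-1}\partial_Xw^2,\qquad |\hat\Pi_0|\le2|\hat w_*|.\tag{4.3}$$
Therefore
$$\partial_tw=\mathcal Lw+\nu\Delta_Lw+\mathcal N,\qquad \mathcal N=(I-\mathbb Q)(F-H\Pi),\qquad w(0)=u_{in}.\tag{4.4}$$

Below, $\mathsf c$ denotes any of the coefficients $J^{-1}-1$, $M^{\pm1}-I$, $H$. These are independent of $X$, and are power series in $\nabla h$ without constant term. Expanding $V$ gives
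$$V=\sum_{j=0}^2\mathsf c_j\nabla_L^jw-\nabla_L\cdot(H\nabla_Lh)\,e_1.\tag{4.5}$$
Here $\mathsf c_j$ is a polynomial without constant term in the $\mathsf c$ and their derivatives. Each monomial contains at most $2-j$ derivatives.

### 4.2 Estimates with loss of derivatives

**Lemma 8.** *Suppose $\|w\|_\lambda\le\epsilon_1$ on $[0,t]$, where $\epsilon_1\lesssim L\epsilon$. Then the following bounds hold at time $t$ in the norm $\|\cdot\|_{\lambda-}$:*
$$h,\ \mathsf c,\ \mathsf c_j=O(\epsilon_1t);\qquad h_t,\ v,\ b,\ U,\ \langle t\rangle U^2,\ \mathcal DM,\ \langle t\rangle\Pi=O(\epsilon_1);$$
$$\mathcal N=O(L\epsilon_1^2);\qquad \mathcal N_{\neq}=O\big(L\epsilon_1\|w_{\neq}(t)\|_\lambda\big).$$

*Proof.* We use the algebra property and $L\epsilon_1T\ll1$. Equation (4.2) bounds $h$, $h_t$ and the coefficients. By (3.7) and $\nu T^2\le1$, both $w_*$ and $\nu\Delta_Lh$ are $O(\epsilon_1/\langle t\rangle)$. This gives the bounds on $b$, $U$ and $\mathcal DM$.

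By (4.5), $\nu V=O(\nu T^3\epsilon_1^2)$, so $F=O(L\epsilon_1^2)$. Absorbing $H\Pi$ in (4.3) gives $\Pi=O(\epsilon_1/\langle t\rangle)$. Hence $H\Pi=O(\epsilon_1^2)$, which proves the bound on $\mathcal N$.

Since $h$ is independent of $X$, every term of $F_{\neq}$ contains a factor $w_{\neq}$ or one of its derivatives. The same argument gives $F_{\neq}=O(L\epsilon_1\|w_{\neq}\|_\lambda)$ and $\Pi_{\neq}=O(\|w_{\neq}\|_\lambda/\langle t\rangle)$. The last bound follows. ∎

### 4.3 The top-order estimate

**Lemma 9.** *If $\|w\|_{\lambda_1}\lesssim\epsilon$ on $[0,t_1]\subset[0,T]$ and $T$ is large, then $\|\mathcal Aw\|\le2\epsilon$ on $[0,t_1]$.*

*Proof.* Put $g=\theta T^{-1}\langle\nabla\rangle h$ and $\Lambda=\Gamma+\nu|\xi_L|^2$, and define
$$E^2=\|\mathcal Aw\|^2+\|Ag\|^2,\qquad D^2=\|\Lambda^{1/2}\mathcal Aw\|^2+\|\Lambda^{1/2}Ag\|^2.$$
We have $\partial_t\mathcal A=-(K\Gamma+\chi q)\mathcal A$. Also $\theta\langle\xi\rangle/T\le2\Gamma$ on the support of $P$. By (3.8), (4.2) and (4.4), a sufficiently large absolute $K$ therefore gives
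$$\tfrac12\tfrac d{dt}E^2+D^2\le\operatorname{Re}\langle\mathcal A\mathcal N,\mathcal Aw\rangle.\tag{4.6}$$
We will bound the right side by $CL^3\beta D^2$. Since $\beta\le L^{-9}$ and $E(0)\le2\epsilon$, this proves the lemma. All low norms $[\,\cdot\,]$ below are supplied by Lemma 8 with $\epsilon_1\approx\epsilon$.

**Step 1: products and coefficients.** Define
$$\|\varphi\|_\pm=\|\Lambda^{\pm1/2}Am\hat\varphi\|,\qquad \|\varphi\|_\sim=\|\Lambda^{-1/2}A\tilde m\hat\varphi\|.$$
Then $\|\varphi\|_-\le\|\varphi\|_\sim$, with equality if $\varphi$ is independent of $X$. Also
$$|\langle\mathcal A\varphi,\mathcal Aw\rangle|\le2\|\varphi\|_-D.\tag{4.7}$$

Since $\nu T^2\lesssim L\Gamma$, we have $\Lambda'\preceq L\Lambda$. Split a product according to which factor has the larger frequency. Lemma 3(c), (3.6) and (2.2) give
$$\|\varphi\psi\|_\sim\lesssim L\big(\|\varphi\|_\sim[\psi]+[\varphi]\|\psi\|_\sim\big).\tag{4.8}$$
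The first term bounds the part in which $\varphi$ has the larger frequency.

The same estimate holds for $\|\cdot\|_-$ *if one factor is independent of $X$*. When that factor has the smaller frequency, use Lemma 4 with $k=k'$. When it has the larger frequency, use $m\le1=m'$.

These estimates persist with an extra weight $\langle\xi\rangle^j$. Summing the power series, using $L\epsilon T\ll1$ and the Fourier support of $h$, we get for $j\le2$
$$\|\nabla^j\mathsf c\|_-\lesssim\|\langle\nabla\rangle^{j+1}h\|_-,\qquad \|\mathsf c_j\|_-\lesssim T^{2-j}\|\langle\nabla\rangle h\|_-.$$
Finally, $\epsilon\langle\nabla\rangle h=\beta g$. So (3.3) and (4.2) give
$$\epsilon\big(\langle t\rangle^{-1}+\nu T^2\big)\|\langle\nabla\rangle h\|_-+\epsilon^2\|\langle\nabla\rangle^2h\|_-+\epsilon\|\nabla h_t\|_-\lesssim L\beta D.\tag{4.9}$$

**Step 2: reaction terms.** By (3.9),
$$\epsilon\big(\|w\|_\sim+\langle t\rangle\|w_*\|_\sim\big)\lesssim\beta D.$$
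With (4.9) this gives $\epsilon\|JU\|_\sim\lesssim L\beta D$. Apply (4.8) and (4.9) successively to $U=J^{-1}(JU)$, to $v=M^{-1}w$, and to $\mathcal DM=\partial_tM+U\cdot\nabla M$. We obtain
$$\epsilon\big(\|U\|_\sim+\|v\|_\sim+\|\mathcal DM\|_\sim\big)\lesssim L^2\beta D.$$

Write $U\cdot\nabla w=\mathcal T+\mathcal R$. Here $\mathcal T$ is the part in which the frequency $\zeta$ of $U$ and the frequency $\xi'$ of $w$ satisfy $\langle\zeta\rangle\le\langle\xi'\rangle$. Then (4.8) yields
$$\|\mathcal R\|_-+\|(\mathcal DM)v\|_-\lesssim L^3\beta D.\tag{4.10}$$

**Step 3: viscous errors.** We have $\nu(1+|\xi_L|^2)\lesssim\Lambda$ and $\|w\|_+\le D/\theta$. Also $[\nabla_L^jw]\lesssim\epsilon T^j$. Hence (4.5) and Step 1 give
$$\nu\|V\|_-\lesssim L\epsilon T\|w\|_++L\epsilon\nu T^2\|\langle\nabla\rangle h\|_-\lesssim L^2\beta D.\tag{4.11}$$

**Step 4: transport.** Use (2.3), keeping only the part $\mathcal T$. The divergence term contributes $O(\epsilon E^2)$. So does the part of $U\cdot\nabla\mathcal Aw$ with $\langle\zeta\rangle>\langle\xi'\rangle$, since there the derivative can be placed on $U$. By (3.3), $\epsilon E^2\lesssim\beta D^2$.

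What remains is the commutator on $\langle\zeta\rangle\le\langle\xi'\rangle$. There
$$|\hat U(\zeta)\cdot\xi'|\le n'\big(|\hat U^1|+\langle t\rangle|\hat U^2|+|\hat U^3|\big)(\zeta).$$
We have $[U]+\langle t\rangle[U^2]\lesssim\epsilon$ and $\Gamma'\preceq\sqrt{\Gamma\Gamma'}$. So (3.10) and Young's inequality give
$$|\operatorname{Re}\langle\mathcal A\mathcal T,\mathcal Aw\rangle|\lesssim\beta D^2.\tag{4.12}$$

**Step 5: the gradient part of the transport.** We claim that
$$\|\mathbb Q\mathcal T\|_-\lesssim L\beta D.\tag{4.13}$$
Split the factor $w$ in $\mathcal T$ as $w^\flat+w^\sharp$, where $w^\flat=P(0,\bar w^2,\bar w^3)$. Both parts are divergence free, and the second component of $w^\sharp$ is $w_*$.

On the support of $\hat w^\flat$ we have $m\le1=m'$. Also $\epsilon|\xi'||\hat w^\flat(\xi')|\lesssim\beta\Gamma'|B'\hat w(\xi')|$ by (3.3).

For $w^\sharp$ use the identities
$$\xi_L\cdot\hat w^\sharp(\xi')=\zeta_L\cdot\hat w^\sharp(\xi'),\qquad \hat U(\zeta)\cdot\xi'=\hat b(\zeta)\cdot\xi_L-\hat U(\zeta)\cdot\zeta.$$
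They bound the Fourier integrand by
$$|\hat U(\zeta)\cdot\xi'|\,\frac{|\xi_L\cdot\hat w^\sharp(\xi')|}{|\xi_L|}\lesssim|\zeta|\,\big(|\hat b|+|\hat U|\big)(\zeta)\,\big(|\hat w|+t|\hat w_*|\big)(\xi').$$
Now use $m\preceq\tilde m'$ and (3.9). For both parts, (4.13) follows from Young's inequality and $\Lambda^{-1/2}A\preceq L\mathcal E(\zeta)(\Lambda')^{-1/2}A'$.

**Step 6: pressure.** Steps 2, 3 and 5 give $\|\mathbb QF\|_-\lesssim L^3\beta D$. By (3.7) and (4.3), $\epsilon T\|\Pi_0\|_-\lesssim\beta D$. Since $[\Pi]\lesssim\epsilon/\langle t\rangle$, Step 1 and (4.3) give
$$\|H\Pi\|_-\lesssim L\epsilon T\|\Pi\|_-+\frac{L\epsilon}{\langle t\rangle}\|H\|_-\lesssim L^3\beta D+L\epsilon T\|H\Pi\|_-.$$
Thus $\|H\Pi\|_-\lesssim L^3\beta D$.

To conclude, write
$$\mathcal N=-\mathcal T+\mathbb Q\mathcal T+(I-\mathbb Q)\big(-\mathcal R+(\mathcal DM)v+\nu V-H\Pi\big).$$
Use (4.12) for the first term and (4.7) for the others. The right side of (4.6) is $O(L^3\beta D^2)$, as required. ∎

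### 4.4 Proof of Proposition 7

**Boundedness.** By Lemma 6, $\|S(t,0)u_{in}\|_{\lambda_1}\le C_*\epsilon$ for some $C_*\ge1$. Assume that $\|w\|_{\lambda_1}\le3C_*\epsilon$ on $[0,t_1]$.

Put $\lambda^+=(\lambda_0+\lambda_1)/2$. Lemmas 9 and 3(b), together with $m\gtrsim\langle\xi\rangle^{-1}$ and $\theta\ge T^{-2}$, give
$$\|w\|_{\lambda^+}\lesssim T^{K+2}\epsilon.$$
Interpolating with the assumption yields
$$\|w\|_\lambda\lesssim L\epsilon\qquad\text{for }\ \lambda=\lambda_1+\frac{\kappa}{K+2}(\lambda^+-\lambda_1).$$
The gap $\lambda-\lambda_1$ absorbs the derivative losses of Lemmas 6 and 8. For $s=0$ this uses that $\lambda_0-\lambda_\infty$ is large. Duhamel's formula for (4.4) now gives
$$\|w(t)\|_{\lambda_1}\le C_*\epsilon+CL^3T\epsilon^2\le2C_*\epsilon.$$
These bounds keep $h$ small and $u$ bounded in $H^3$. By continuity, $u$ and $h$ exist on $[0,T]$, and $\|w\|_{\lambda_1}\le2C_*\epsilon$ there.

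**Decay.** For $\lambda\le\lambda_1$, Lemmas 6 and 8 give
$$\|w_{\neq}(t)\|_{\lambda-}\lesssim\epsilon e^{-\nu^{1/3}t}+L\epsilon\int_0^te^{-\nu^{1/3}(t-\tau)}\|w_{\neq}(\tau)\|_\lambda\,d\tau.$$
Since $L\epsilon T\le1/L$, applying this $j$ times gives the bound $C_j\epsilon(e^{-\nu^{1/3}t}+L^{-j})$ at a correspondingly smaller radius. Take $j\ge d/\kappa$.

**Return to $f$.** We have $y+\bar u^1=Y+\bar v^1$. Hence
$$f\circ(\mathrm{id}+\phi)=v-he_1,\qquad \phi=(-t\bar v^1,h,0)=O(\epsilon t).$$
This composition commutes with averaging in the first variable. Moreover $v_{\neq}=M^{-1}w_{\neq}$ and $v^2_{\neq}=w^2_{\neq}+h_Zv^3_{\neq}$. The proposition follows from Lemma 2(b), Lemma 8 and (3.7). ∎

## 5. The interval $[T,c_0/\epsilon]$

Assume the hypotheses of Theorem 1, and choose $T=\nu^{-1/(3-\kappa)}$. Then $\nu T^3=L$ and $\epsilon\le T^{s-2+\kappa-2\delta}$, so (3.1) holds. Proposition 7 gives (1.2) and (1.4) on $[0,T]$ at radius $\lambda_2$. Since $\nu^{1/3}T=L^{1/3}$, it also gives
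$$\|f_{\neq}(T)\|_{\lambda_2}\lesssim\nu^{16+2\alpha}.\tag{5.1}$$
From now on $T\le t\le c_0/\epsilon\le1/\nu$.

### 5.1 The reference streak

Let $\mathsf u$ be the streak with $\mathsf u(T)=\bar u(T)$. Then $\mathsf u^\perp$ solves the 2D Navier–Stokes equations, and
$$(\partial_t+\mathsf u^\perp\cdot\nabla-\nu\Delta)\mathsf u^1=-\mathsf u^2.$$
Apply Lemma 2(a) with the weight $W_{\lambda_2}\exp(-C\epsilon(t-T)\langle\xi\rangle^s)$, with $C$ large and then $c_0$ small. The weighted norm of $\mathsf u^\perp$ is nonincreasing, and that of $\mathsf u^1$ grows at rate $O(\epsilon)$. Thus
$$\|\mathsf u^\perp\|_{\lambda_2-}\lesssim\epsilon,\qquad \|\mathsf u^1\|_{\lambda_2-}\lesssim\epsilon t\le c_0.\tag{5.2}$$

We use the coordinates of §4.1, but now define $h$ by $Y=y+\mathsf u^1$. By Lemma 2(b), in these coordinates $h=O(c_0)$ and $\mathsf u^\perp=O(\epsilon)$ at a radius $\lambda_3=\lambda_2-$. Fix $\lambda_4=\lambda_3-$.

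Let $\mathsf v=(Y,\mathsf u^\perp)$ be the full streak velocity. In this section $\nabla$ and $\Delta$ inside equations denote the physical operators. We have $(\partial_t+\mathsf v\cdot\nabla-\nu\Delta)Y=0$, and the same holds for $X=x-tY$. Therefore, in the new coordinates,
$$\partial_t+\mathsf v\cdot\nabla-\nu\Delta\quad\text{becomes}\quad \partial_t+\mathsf u^3\partial_Z-\nu J^{-1}(I+H):\nabla_L^2.\tag{5.3}$$

The difference $r=u-\mathsf u$ solves
$$(\partial_t+\mathsf v\cdot\nabla-\nu\Delta)r=-(I-2\mathbb Q_h)(r\cdot\nabla\mathsf v)-(I-\mathbb Q_h)(r\cdot\nabla r).\tag{5.4}$$
Here $\mathbb Q_h$ is the physical projection onto gradients. By (4.1),
$$\mathbb Q_h=J^{-1}M^{\mathsf T}(I+\mathbb QH)^{-1}\mathbb QM.\tag{5.5}$$
Note that $r\cdot\nabla\mathsf v$ involves only $r^\perp$.

### 5.2 Stability with polynomial loss

Work in the new coordinates. Put $\varpi=|k|/|\xi_L|$ and
$$A_1=W_{\lambda_4}e^{-K_1\epsilon(t-T)\langle\xi\rangle^s},\qquad m_1=e^{-3\int_T^t\varpi\,d\tau},\qquad \mathsf r=A_1m_1(\epsilon r^1,r^2,r^3).$$
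The constant $K_1$ will be large, with $K_1c_0$ small.

For $k\ne0$,
$$\int_T^t\varpi\,d\tau=\Big|\operatorname{arsinh}\frac{\eta-kT}\rho-\operatorname{arsinh}\frac{\eta-kt}\rho\Big|\le2\log\langle t\rangle.$$
The $\eta$- and $\rho$-derivatives of $\operatorname{arsinh}(\eta/\rho)$ are bounded by $(\rho^2+\eta^2)^{-1/2}$ and $1/\rho$ respectively. Consequently $\nu^6\lesssim m_1\le1$, and for $k=k'$,
$$m_1\preceq m_1',\qquad |l'|\,|\log m_1-\log m_1'|\preceq1.\tag{5.6}$$

Consider the $L^2$ spaces with weights $A_1m_1$ and $\langle\xi_L\rangle^{-1}A_1m_1$, and, on $k\neq0$, with weights $\varpi^{\pm1/2}A_1m_1$. By (5.6) and $W_\lambda(\xi)\le W_\lambda(\xi')W_\lambda(\zeta)$, multiplication by any coefficient $\mathsf c$ has norm $O(c_0)$ on each of them. Multiplication by $\nabla\mathsf u^\perp$ has norm $O(\epsilon)$. By (5.5), $\mathbb Q_h$ is bounded on them.

We now list the contributions of (5.3) and (5.4) to $\frac12\frac d{dt}\|\mathsf r\|^2$. The weights and the term $\nu\Delta_L$ give
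$$-3\|\varpi^{1/2}\mathsf r\|^2-K_1\epsilon\|\langle\xi\rangle^{s/2}\hat{\mathsf r}\|^2-\nu\|\nabla_L\mathsf r\|^2.$$
The other terms are bounded as follows.

* **Transport.** By (2.1), (2.3) and (5.6), the term $\mathsf u^3\partial_Zr$ contributes $O(\epsilon)\|\langle\xi\rangle^{s/2}\hat{\mathsf r}\|^2$.

* **Viscous error.** Estimate $\nu(J^{-1}(I+H)-I):\nabla_L^2r$ with the weight $\langle\xi_L\rangle^{-1}A_1m_1$. It contributes $O(c_0\nu)(\|\nabla_L\mathsf r\|^2+\|\mathsf r\|^2)$.

* **Lift-up and cross flow.** The term $(r\cdot\nabla Y)e_1$ contributes $O(\epsilon)\|\mathsf r\|^2$, because the first component carries the weight $\epsilon$. The term $(I-2\mathbb Q_h)(0,r\cdot\nabla\mathsf u^\perp)$ also contributes $O(\epsilon)\|\mathsf r\|^2$.

* **Linear pressure.** We have $M((r\cdot\nabla Y)e_1)=(r^2-h_Zr^3)e_1$, and the symbol of $\mathbb Q$ satisfies $|\mathbb Qe_1|=\varpi$. By (5.5), the term $2\mathbb Q_h((r\cdot\nabla Y)e_1)$ contributes at most $(2+Cc_0)\|\varpi^{1/2}\mathsf r\|^2$.

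* **Nonlinearity.** Use the algebra property for $A_1$, together with $\epsilon m_1\gtrsim\nu^7$. The contribution is at most
$$C\nu^{-14}\|\mathsf r\|^2\|\nabla_L\mathsf r\|\le\tfrac\nu2\|\nabla_L\mathsf r\|^2+C\nu^{-29}\|\mathsf r\|^4.$$

These constants do not depend on $K_1$ as long as $K_1c_0$ is small. Choose $K_1$ large and then $c_0$ small. Since $\nu\le\epsilon$, we obtain
$$\frac d{dt}\|\mathsf r\|^2\le C\nu^{-29}\|\mathsf r\|^4.$$

At time $T$ we have $r\circ(\mathrm{id}+\bar u^1e_2)=f_{\neq}$. So (5.1) and Lemma 2(b) give $\|\mathsf r(T)\|\lesssim\nu^{16+2\alpha}$. The time interval has length at most $1/\nu$, and $\nu^{-30}\|\mathsf r(T)\|^2\ll1$. Hence $\|\mathsf r(t)\|\le2\|\mathsf r(T)\|$. The solution therefore continues to time $c_0/\epsilon$, and
$$\|r(t)\|_{\lambda_4-}\lesssim\nu^{9+2\alpha}.\tag{5.7}$$

### 5.3 End of the proof of Theorem 1

For $t\ge T$ we have $(f-\mathsf u)\circ(\mathrm{id}+\phi)=r$, where $\phi=(-t\bar r^1,h,0)=O(c_0)$. Also $\epsilon\langle t\rangle^{-1}\langle\nu t^3\rangle^{-\alpha}\gtrsim\nu^{2+2\alpha}$. Thus Lemma 2(b), (5.2) and (5.7) prove (1.2) and (1.4) on $[T,c_0/\epsilon]$.

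These two estimates now hold on all of $[0,c_0/\epsilon]$, at a radius that leaves room for one more derivative.

It remains to prove (1.3). Averaging in $x$ is invariant under shifts in $x$. With $\mathbb P^\perp$ the Leray projection in $(y,z)$, the averaged equations are
$$(\partial_t-\nu\Delta)\bar u^\perp=-\mathbb P^\perp\nabla_{y,z}\cdot\overline{f^\perp\otimes f^\perp},\qquad (\partial_t-\nu\Delta)\bar u^1+\bar u^2=-\nabla_{y,z}\cdot\overline{f^\perp f^1}.$$
Their right sides are $O(\epsilon^2)$ and $O(\epsilon^2\langle t\rangle)$ in $\|\cdot\|_{\lambda_\infty}$. Duhamel's formula, applied first to $\bar u^\perp$ and then to $\bar u^1$, gives (1.3). ∎
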